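\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\bp}{\bar\partial}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\dv}{div}

\title[Minimal surfaces with small data in Sobolev spaces]{Global existence for the minimal surface equation in Minkowski space time with small data in unweighted Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A graph $x^{n+1}=\phi(t,x)$ in Minkowski space time is a time-like minimal surface when
\[
\partial_t\frac{\phi_t}{\sqrt{1+|\nabla\phi|^2-\phi_t^2}}-\sum_{i=1}^n\partial_i\frac{\phi_i}{\sqrt{1+|\nabla\phi|^2-\phi_t^2}}=0. \tag{1.1}
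\]
We prove that for $n\ge2$ this equation has a global solution as soon as the data
\[
\phi|_{t=0}=f_0,\qquad \phi_t|_{t=0}=f_1 \tag{1.2}
\]
are small in $H^s\times H^{s-1}$ with $s>n/2+2$. This is the whole range of the classical local existence theorem \cite{HKM}, and no weight or symmetry is assumed.

The proof works in any codimension. We raise indices with $m=\operatorname{diag}(1,-1,\dots,-1)$ and write $\partial=(\partial_t,\nabla)$, $\Box=\partial^\alpha\partial_\alpha$ and $Q_0(u,v)=\partial^\alpha u\,\partial_\alpha v$. For $\phi$ with values in $\R^d$ let $h^{IJ}=\delta^{IJ}-Q_0(\phi^I,\phi^J)$. The graph is minimal when $\phi$ solves the Euler--Lagrange equation of $\mathcal L(\partial\phi)=1-\sqrt{\det h}$,
\[
\partial_\alpha\big(\sqrt{\det h}\,h^{-1}\partial^\alpha\phi\big)=0, \tag{1.3}
\]
which is (1.1) if $d=1$. Put $U=(f_1,\nabla f_0)$.

\begin{theorem}
Let $n\ge2$, $d\ge1$ and $s>n/2+2$. There is $\varepsilon>0$ such that if $\|U\|_{H^{s-1}}\le\varepsilon$, then (1.2)--(1.3) has a unique $C^2$ solution on $\R^{1+n}$. It satisfies $\partial\phi\in C(\R;H^{s-1})$ and
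\[
\sup_t\|\partial\phi(t)\|_{H^{s-1}}\le C\|U\|_{H^{s-1}}.
\]
There are solutions of $\Box\phi^\pm=0$ with $\|\partial(\phi-\phi^\pm)(t)\|_{H^{s-1}}\to0$ as $t\to\pm\infty$.
\end{theorem}

For existence, a scale invariant condition in homogeneous Besov spaces is enough.

\begin{theorem}
Let $n\ge2$ and $d\ge1$. There is $\varepsilon>0$ such that if $U$ tends to zero at infinity and
\[
\|U\|_{\dot B^{(n-1)/2}_{2,1}}^2\,\|U\|_{\dot B^{n/2+1}_{2,1}}\le\varepsilon^3,
\]
then (1.2)--(1.3) has a unique $C^2$ solution on $\R^{1+n}$. Each of these two norms of $\partial\phi(t)$ is at most a constant times its initial value.
\end{theorem}

Theorem 2 allows infinite energy. For instance, it covers small symbols $U$ of any order below $-1/2$.

Lindblad \cite{L} proved global existence for (1.1) with small data in $C_0^\infty$ and, if $n\ge2$, with data that decay sufficiently fast. See also Brendle \cite{B}, Allen, Andersson and Isenberg \cite{AAI} for higher codimension, Wong \cite{W} for $n=1$, and Cai, Lei and Masmoudi \cite{CLM} for weighted data when $n=2$. Stefanov \cite{S} showed that smallness in unweighted Sobolev spaces suffices if $n\ge4$, or if $n=3$ and the data are radial, and he asked whether it suffices if $n=2$. Theorem 1 answers this question. For $n=2$, Wang and Zhou \cite{WZ} treated radial data in the critical space $H^2\times H^1$. For $n=3$, Gao, Li and Yin \cite{GLY} studied a class of cubic systems containing (1.1). They obtained the lifespan $e^{c/\varepsilon^2}$ for data of size $\varepsilon$ in $H^5\times H^4$, and global existence with a weight $\jb x^\mu$, $\mu>0$.

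The main new cases here are thus $n=2$ and $n=3$. We do not reach the range $n/2+1<s\le n/2+2$ between scaling and the classical theory. Local existence is known in part of that range, by Ai, Ifrim and Tataru \cite{AIT} and Moschidis and Rodnianski \cite{MR}.

We use the equation both in the divergence form
\[
\Box\phi=-\partial_\alpha F^\alpha,\qquad F^\alpha=\big(\sqrt{\det h}\,h^{-1}-1\big)\partial^\alpha\phi, \tag{1.4}
\]
and in the equivalent form given by the induced metric $g$,
\[
\Box_g\phi=0,\qquad \Box_g=\Box+\gamma^{\alpha\beta}\partial_\alpha\partial_\beta,\qquad \gamma^{\alpha\beta}=\partial^\alpha\phi\cdot h^{-1}\partial^\beta\phi. \tag{1.5}
\]
The difficulty for $n\le3$ is that free waves with $H^s$ data need not lie in $L^2_tL^\infty_x$. We estimate null forms in space-time $L^2$ instead, using three observations.

First, the light cones of $g$ lie inside those of $m$, as is familiar in Born--Infeld theory \cite{GH}. The energy flux through \emph{flat} null planes therefore has a sign, and no optical function is needed. Second, the same flux controls the amplitudes in the flat plane wave decomposition of $\phi$, with the loss of one derivative. These two facts give the bilinear estimate. Third, half a derivative is recovered in the energy estimate by integrating by parts only where one amplitude dominates another.

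Proving bilinear estimates from fluxes goes back to Klainerman and Machedon \cite{KM}. Plane waves were paired with null planes by Tataru \cite{T} and, on curved backgrounds, by Klainerman and Rodnianski \cite{KR}. The idea of balancing the derivatives in the energy estimate comes from \cite{AIT}, where it is carried out differently. Bilinear estimates take the place of decay in the work of Ifrim and Tataru \cite{IT}, and in \cite{WZ} and \cite{ZZ}. Writing commutators as averages of translates is as in Tao \cite{Ta}.

\section{The estimates on null planes}

Let $\jb x=(1+|x|^2)^{1/2}$ and let $\|\cdot\|_2$ be the norm in $L^2(\R^n)$. The spaces $L^qL^r$ and $L^q=L^qL^q$ are taken over $[0,T]\times\R^n$, and constants never depend on $T$. For $\omega\in S^{n-1}$ put $\ell_\omega=(1,-\omega)$, $\bp_\omega=\nabla+\omega\partial_t$ and $L_\omega=\omega\cdot\bp_\omega=\ell_\omega^\alpha\partial_\alpha$. Then
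\[
\partial\psi=\psi_t\,\ell_\omega+(0,\bp_\omega\psi). \tag{2.1}
\]
The derivatives $\bp_\omega$ are tangent to the planes $\Sigma_{\omega,c}=\{t-x\cdot\omega=c,\ 0\le t\le T\}$, which we give the measure $dt\,dx'$, $x'\in\omega^\perp$. The norm
\[
\|\psi\|_E=\|\partial\psi\|_{L^\infty L^2}+\sup_{\omega,c}\|\bp_\omega\psi\|_{L^2(\Sigma_{\omega,c})} \tag{2.2}
\]
is invariant under the spatial translations $\tau_yv=v(\cdot-y)$. Integration in the direction $\omega$ gives
\[
\|v\|_{L^2(\Sigma_{\omega,c})}^2\le2\|v\|_{L^2}\|\nabla v\|_{L^2}. \tag{2.3}
\]

\begin{lemma}
Let $\partial\phi,\partial\psi,R\in C^\infty([0,T];H^\infty)$, with $|\partial\phi|$ small, and let $A=\mathcal L''(\partial\phi)$. If $\partial_\alpha(A^{\alpha\beta}\partial_\beta\psi+R^\alpha)=0$, then
\begin{multline*}
\|\psi\|_E^2\lesssim\|\partial\psi(0)\|_2^2+\|R\|_{L^\infty L^2}^2+\sup_{\omega,c}\|R\|^2_{L^2(\Sigma_{\omega,c})}\\
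+\sup_\Omega\Big|\int_\Omega\tfrac12(\partial_tA)[\partial\psi,\partial\psi]+\partial_tR\cdot\partial\psi\Big|, \tag{2.4}
\end{multline*}
where $\Omega$ runs over the sets $\{0\le t\le T'\}$, $T'\le T$, and $\{0\le t\le T,\ t-x\cdot\omega\le c\}$.
\end{lemma}

\begin{proof}
Let $b=L_\omega\phi$ and $q\in\R^d$. Since $\ell_\omega$ is null, adding $\tau\,\ell_\omega\otimes q$ to $\partial\phi$ changes $h$ into $h-\tau(bq^T+qb^T)$. This multiplies $\det h$ by
$(1-\tau q^Th^{-1}b)^2-\tau^2(b^Th^{-1}b)(q^Th^{-1}q)$. Hence
\[
A[\ell_\omega\otimes q,\ell_\omega\otimes q]=\sqrt{\det h}\,(b^Th^{-1}b)(q^Th^{-1}q)\ge0. \tag{2.5}
\]
The divergence of
\[
J^\alpha=(A^{\alpha\beta}\partial_\beta\psi+R^\alpha)\cdot\psi_t-\delta^\alpha_0\big(\tfrac12A[\partial\psi,\partial\psi]+R\cdot\partial\psi\big)
\]
is minus the integrand in (2.4). If $\xi$ is a covector with $\xi_0=1$ and $\partial\psi=\xi\otimes\psi_t+\zeta$, then $\zeta_0=0$ and
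\[
J\cdot\xi=\tfrac12A[\xi\otimes\psi_t,\xi\otimes\psi_t]-\tfrac12A[\zeta,\zeta]-R\cdot\zeta .
\]
As $A$ is close to $m$, we get $J^0\ge|\partial\psi|^2/8-C|R|^2$. By (2.5) we also get $J\cdot\ell_\omega\ge|\bp_\omega\psi|^2/8-C|R|^2$. Apply the divergence theorem first to the strips and then to the other sets $\Omega$.
\end{proof}

We turn to the null forms. Let $Q_{\alpha\beta}(u,v)=\partial_\alpha u\,\partial_\beta v-\partial_\beta u\,\partial_\alpha v$, and let $|Q(u,v)|$ be the sum of $|Q_0(u,v)|$ and all $|Q_{\alpha\beta}(u,v)|$. We use the same notation for covectors in place of gradients. By (2.1),
\[
|Q(\ell_\omega,\partial v)|\approx|\bp_\omega v|,\qquad |Q(u,v)|\lesssim|\bp_\omega u||\partial v|+|\partial u||\bp_\omega v|. \tag{2.6}
\]
Writing $v_j=\partial_jv$, we have
\begin{gather*}
Q_0(u,v_t)=u_t\Box v+\textstyle\sum_jQ_{0j}(u,v_j),\qquad Q_{ij}(u,v_t)=Q_{0j}(u,v_i)-Q_{0i}(u,v_j),\\
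Q_{0i}(u,v_t)=-u_i\Box v+Q_0(u,v_i)+\textstyle\sum_jQ_{ji}(u,v_j).
\end{gather*}
So time derivatives can be exchanged for space derivatives:
\[
|Q(u,v_t)|\lesssim|Q(u,\nabla v)|+|\partial u||\Box v|,\qquad |\bp_\omega v_t|\lesssim|\bp_\omega\nabla v|+|\Box v|. \tag{2.7}
\]

A \emph{contraction} $\cK(\xi,\eta,\xi_1,\dots,\xi_{2k})$, $k\ge1$, is a product of $k+1$ factors $Q_0$ in which each argument occurs once. A \emph{monomial} is a vector $M(\xi,\xi_1,\dots,\xi_{2k})$ such that $M\cdot\eta$ is a contraction. Every contraction is a linear combination of a bounded number of terms
\[
Q(\xi,\xi_i)\,Q'(\eta,\xi_j)\prod Q_0(\xi_l,\xi_{l'}),\qquad i\ne j, \tag{2.8}
\]
where $Q,Q'$ are null forms and the product is over the remaining arguments. This is clear unless $\xi$ is paired with $\eta$, and then it follows from
\[
Q_0(\xi,\eta)Q_0(\xi_i,\xi_j)=Q_0(\xi,\xi_j)Q_0(\eta,\xi_i)+\tfrac12Q_{\alpha\beta}(\xi,\xi_i)Q^{\alpha\beta}(\eta,\xi_j).
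\]

Next we decompose into plane waves. Frequencies $\lambda,\mu,\nu$ range over $2^{\mathbb Z}$. Let $\beta\ge0$ be smooth, even and supported in $1/2\le|\rho|\le2$, with $\sum_\lambda\beta(\rho/\lambda)=1$ for $\rho\neq0$. Let $P_\lambda$ have symbol $\beta(|\xi|/\lambda)$ and kernel $K_\lambda$, and put $\phi_\lambda=P_\lambda\phi$. Define
\[
\cR_\lambda v(\omega,r)=\tfrac12(2\pi)^{-n}\int_\R e^{ir\rho}|\rho|^{n-1}\beta(\rho/\lambda)\hat v(\rho\omega)\,d\rho .
\]
This is even in $(\omega,r)$, and $\cR_\lambda\partial_jv=\omega_j\partial_r\cR_\lambda v$. Polar coordinates give
\[
P_\lambda v(x)=\int\cR_\lambda v(\omega,x\cdot\omega)\,d\omega,\qquad\|\cR_\lambda v\|_{L^2(d\omega dr)}\lesssim\lambda^{(n-1)/2}\|P_\lambda v\|_2. \tag{2.9}
\]
The \emph{amplitude} of $\phi_\lambda$ is $z_\lambda(t,\omega,c)=(\partial_t-\partial_r)\cR_\lambda\phi(t,\omega,r)|_{r=t-c}$. Since terms odd in $\omega$ integrate to zero,
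\[
\partial\phi_\lambda(t,x)=\int\ell_\omega\,z_\lambda(t,\omega,t-x\cdot\omega)\,d\omega,\qquad \partial_tz_\lambda=\cR_\lambda\Box\phi\,\big|_{r=t-c}. \tag{2.10}
\]
Put $W_\lambda=\|\sup_{0\le t\le T}|z_\lambda|\,\|_{L^2(d\omega dc)}$. Using (2.6) and integrating first over $\Sigma_{\omega,c}$ we get the bilinear estimate
\[
\|Q(\phi_\lambda,\psi)\|_{L^2}\lesssim\int\big\|\sup_t|z_\lambda|\big\|_{L^2(dc)}\,d\omega\ \|\psi\|_E\lesssim W_\lambda\|\psi\|_E. \tag{2.11}
\]

We also need the Strichartz estimate $\|e^{\pm it\sqrt{-\Delta}}P_\lambda f\|_{L^4L^\infty}\lesssim\lambda^{n/2-1/4}\|f\|_2$, valid for $n\ge2$ \cite{KT}. It implies that if $\|\partial_c\Phi\|\lesssim\kappa\|\Phi\|$ in $L^2(d\omega dc)$, then
\[
\Big\|\int\Phi(\omega,t-x\cdot\omega)\,d\omega\Big\|_{L^4L^\infty}\lesssim\kappa^{1/4}\|\Phi\|_{L^2(d\omega dc)}. \tag{2.12}
\]
Indeed, the part of $\Phi$ with frequency $\lambda$ in $c$ gives two half waves of frequency $\lambda$ and $L^2$ norm $\lesssim\lambda^{-(n-1)/2}\min(1,\kappa/\lambda)\|\Phi\|$.

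The last lemma of this section will bound $W_\lambda$ by the flux.

\begin{lemma}
Let $u$ have spatial Fourier support in $|\xi|\le2\mu$, let $B\in L^2$, and put $\Theta(t,\omega,r)=\partial_r\cR_\lambda[B(t)\,\bp_\omega u(t)](\omega,r)$. Then
\[
\Big\|\int_0^T|\Theta(t,\omega,t-c)|\,dt\Big\|_{L^2(d\omega dc)}\lesssim\lambda^{(n+1)/2}\mu^{(n-1)/2}\|B\|_{L^2}\|u\|_E. \tag{2.13}
\]
\end{lemma}

\begin{proof}
For $v\in L^1(\R^n)$ we have $\partial_r\cR_\lambda v=\int k_\lambda(r-x\cdot\omega)v(x)\,dx$ with $\int|k_\lambda|\,dr\lesssim\lambda^n$. So the time integral is at most
\[
\|u\|_E\int|k_\lambda(c'-c)|\,\|B\|_{L^2(\Sigma_{\omega,c'})}\,dc',
\]
and Young's inequality proves (2.13) if $\mu\ge\lambda$.

Let $\mu<\lambda$. Choose a Schwartz function $G$ with $\hat G=1$ on $|\xi|\le2$, and put $B_{t,y}(x)=\mu^nG(\mu x)B(t,x+y)$. As $\bp_\omega u=\mu^nG(\mu\,\cdot)*\bp_\omega u$,
\[
\Theta(t,\omega,r)=\int\bp_\omega u(t,y)\,\partial_r\cR_\lambda B_{t,y}(\omega,r-y\cdot\omega)\,dy .
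\]
Apply the Cauchy--Schwarz inequality in $(t,y)$ with the weight $\jb{\mu(t-c-y\cdot\omega)}$. Since
\[
\iint|\bp_\omega u|^2\jb{\mu(t-c-y\cdot\omega)}^{-2}\,dy\,dt\lesssim\mu^{-1}\|u\|_E^2,
\]
the square of the left side of (2.13) is bounded by a constant times
\[
\mu^{-1}\|u\|_E^2\iint\|\jb{\mu r}\partial_r\cR_\lambda B_{t,y}\|_{L^2(d\omega dr)}^2\,dy\,dt .
\]
By Plancherel's theorem in $r$ and $\mu<\lambda$, we have $\|\jb{\mu r}\partial_r\cR_\lambda v\|^2\lesssim\lambda^{n+1}\|\jb{\mu x}v\|_2^2$. Finally, $\iint\|\jb{\mu x}B_{t,y}\|_2^2\,dy\,dt\lesssim\mu^n\|B\|_{L^2}^2$.
\end{proof}

\section{The proof using plane waves}

Put $e_\lambda=\|P_\lambda U\|_2$. We first assume that $U\in H^\infty$ and
\[
\sum_\lambda\lambda^{(n-1)/2}\jb\lambda^{3/2}e_\lambda\le\varepsilon. \tag{3.1}
\]
By the classical theory \cite{HKM}, \cite[Ch.~2]{M}, there is a solution with $\partial\phi\in C^\infty([0,T];H^\infty)$ for some $T>0$. It continues as long as $\partial\phi$ stays uniformly small and $\partial^2\phi$ stays bounded. Let $Y=L^{4/3}L^2\cap L^\infty L^2$, and set
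\begin{align*}
E_\lambda&=\|\phi_\lambda\|_E+\|\Box_g\phi_\lambda\|_{L^2}+\jb\lambda^{-1}\|\Box\phi_\lambda\|_Y+\jb\lambda^{-2}\|\partial_t\Box\phi_\lambda\|_Y,\\
w_\lambda&=\jb\lambda^{1/2}W_\lambda+\lambda^{(n-1)/2}\jb\lambda^{3/2}E_\lambda,\qquad \delta=\delta(T)=\sum_\lambda w_\lambda .
\end{align*}
Fix $N>n/2+1$, with $N>s$ in the case of Theorem 1, and put
\[
\tilde E_\lambda=\sum_{\nu\le\lambda}(\nu/\lambda)^NE_\nu+\sum_{\nu>\lambda}(\jb\nu/\jb\lambda)^{7/4}E_\nu. \tag{3.2}
\]
We shall show that if $\delta\le\delta_0$, a small constant, then
\begin{align*}
E_\lambda&\lesssim e_\lambda+\delta\tilde E_\lambda, \tag{3.3}\\
W_\lambda&\lesssim\lambda^{(n-1)/2}\jb\lambda\,(e_\lambda+\delta\tilde E_\lambda). \tag{3.4}
\end{align*}

\subsection*{Blocks}
A \emph{simple block} of frequency $\mu$ is a spatial translate of a component of $\phi_\mu$. A \emph{differentiated block} is $\jb\mu^{-1}\partial_t$ applied to a simple one. If $u$ is simple, then $P_\lambda u$ and $\mu^{-1}\nabla u$ are averages of translates of $u$ against measures of bounded mass (total variation).

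Let $u$ be simple of frequency $\mu$ with amplitude $z$, and let $\kappa=\jb\mu$. Let $Z,\dot Z,\Phi$ be the convolutions in $c$ of $|z|$, $|\partial_tz|$, $\sup_t|z|$ with $\kappa\jb{\kappa c}^{-2}$. Then $Z\le\Phi$, $\|\Phi\|_{L^2(d\omega dc)}\lesssim W_\mu$ and, for $j\ge0$,
\[
|\partial_c^jz|\lesssim\kappa^jZ,\qquad|\partial_c^j\partial_tz|\lesssim\kappa^j\dot Z,\qquad|\partial_c^j\Phi|\lesssim\kappa^j\Phi. \tag{3.5}
\]
Write $[Z](t,x)=\int Z(t,\omega,t-x\cdot\omega)\,d\omega$. Bernstein's inequality in $c$ and (2.9) give $[Z]\lesssim\mu^{n/2}\|\partial\phi_\mu(t)\|_2$ and $[\dot Z]\lesssim\mu^{n/2}\|\Box\phi_\mu(t)\|_2$. We have $\mu^{n/2}E_\mu\le\jb\mu^{-1}w_\mu$, so together with (2.12) this yields
\[
\|[Z]\|_{L^\infty}\lesssim\jb\mu^{-1}w_\mu,\qquad\|[Z]\|_{L^4L^\infty}\lesssim\jb\mu^{-1/4}w_\mu,\qquad\|[\dot Z]\|_{L^{4/3}L^\infty}\lesssim w_\mu. \tag{3.6}
\]
Let $v$ be simple of frequency $\nu$, and let $D^i$ be any space-time derivative of order $i$. For $i,j\le2$,
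\begin{gather*}
\begin{gathered}
\|\partial D^iu\|_{L^\infty L^2}\lesssim\jb\mu^iE_\mu,\qquad\|\partial D^iu\|_{L^\infty}\lesssim\jb\mu^{i-1}w_\mu,\\
\|\partial D^iu\|_{L^4L^\infty}\lesssim\jb\mu^{i-1/4}w_\mu,
\end{gathered}\tag{3.7}\\
\|Q(D^iu,D^jv)\|_{L^2}\lesssim\jb\mu^{i-1/2}\jb\nu^jw_\mu E_\nu. \tag{3.8}
\end{gather*}
For space derivatives these follow from (2.10), (2.11) and (3.6). Time derivatives are removed by $\partial_t^2=\Delta+\Box$ and (2.7). The resulting terms with $\Box u$ or $\Box v$ are controlled by the $Y$ norms in $E_\mu,E_\nu$ and Bernstein's inequality. Applying Bernstein's inequality to (3.8), with $E$ at the higher frequency, gives
\[
\|Q(u,Dv)\|_{L^2L^\infty}\lesssim w_\mu w_\nu. \tag{3.9}
\]
Summation over the frequencies gives
\[
\begin{gathered}
\|\partial\phi\|_{L^\infty}+\|\partial^2\phi\|_{L^\infty}+\|\partial\phi\|_{L^4L^\infty}+\|Q(\phi,\partial\phi)\|_{L^2L^\infty}\lesssim\delta,\\
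\|Q(\phi,D^jv)\|_{L^2}\lesssim\delta\jb\nu^jE_\nu .
\end{gathered}\tag{3.10}
\]

\subsection*{The wave equations}
Each component of $F$ is a sum over $k\ge1$ of monomials in $2k+1$ gradients of components of $\phi$, with coefficients of absolute sum at most $C^k$. Inserting $\phi=\sum\phi_\mu$ in each argument, we get terms $\cM=M(\partial u_0,\dots,\partial u_{2k})$ with simple blocks $u_i$ of frequency $\mu_i$. Bounds of the form $C^kE_\nu\prod_{i=1}^{2k}w_{\mu_i}$ with $\nu\ge\lambda/(32k)$ sum to
\[
\sum_kC^kk^N\delta^{2k}\tilde E_\lambda\lesssim\delta^2\tilde E_\lambda,
\]
even with an extra factor $(\jb\nu/\jb\lambda)^{7/4}$ for $\nu>\lambda$. We use this without further comment.

By (2.8), $|\cM|\lesssim\sum_{i\ge1}|Q(u_0,u_i)|\prod_{l\ne0,i}|\partial u_l|$, whatever the order of the frequencies. By (3.7) and (3.8), for $j\le2$,
\[
\begin{aligned}
\|\cM\|_{L^2}+\|\cM\|_{L^\infty L^2}&\le C^kE_{\mu_0}\prod_{i\ge1}\jb{\mu_i}^{-1/2}w_{\mu_i},\\
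\|D^j\cM\|_Y&\le C^k\jb{\max\mu_i}^jE_{\mu_0}\prod_{i\ge1}\jb{\mu_i}^{-1/4}w_{\mu_i}.
\end{aligned}\tag{3.11}
\]
Now number the blocks so that $\mu_0\ge\mu_1\ge\cdots$. Then $P_\lambda\cM=0$ unless $\lambda/(12k)\le\mu_0\le4\lambda+8k\mu_1$. If also $\mu_0>8\lambda$, then $\jb{\mu_0}^j\jb{\mu_1}^{-1/4}\lesssim k\jb\lambda^j(\jb{\mu_0}/\jb\lambda)^{7/4}$. Hence
\[
\|D^jP_\lambda F\|_Y\lesssim\jb\lambda^j\delta^2\tilde E_\lambda,\qquad j\le2. \tag{3.12}
\]
By (1.4) this proves (3.3) for the last two terms in $E_\lambda$.

To prove (3.4), let $p=\cR_\lambda F^0|_{r=t-c}$. By (1.4) and (2.10),
\[
\partial_t(z_\lambda+p)=\partial_r\cR_\lambda(F\cdot\ell_\omega)\big|_{r=t-c}.
\]
By (2.8) and (2.1), $\cM\cdot\ell_\omega$ is a linear combination of terms $B\,\bp_\omega u_j$, $j\ge1$, with bounded coefficients depending only on $\omega$. Here $B=Q(u_0,u_i)\prod Q_0(u_l,u_{l'})$, so $\|B\|_{L^2}\le C^kE_{\mu_0}\prod_{l\ne0,j}w_{\mu_l}$. Since $\mu_j^{(n-1)/2}E_{\mu_j}\le w_{\mu_j}$, Lemma 2 gives
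\[
\Big\|\int_0^T|\partial_t(z_\lambda+p)|\,dt\Big\|_{L^2(d\omega dc)}\lesssim\lambda^{(n+1)/2}\delta^2\tilde E_\lambda .
\]
From $\sup_t|p|^2\le|p(0)|^2+2\int|p||\partial_tp|\,dt$, (2.9) and (3.12) we get $\|\sup_t|p|\|\lesssim\lambda^{(n-1)/2}\jb\lambda^{1/2}\delta^2\tilde E_\lambda$. As $\|z_\lambda(0)\|\lesssim\lambda^{(n-1)/2}e_\lambda$, (3.4) follows.

We next need a commutator formula. Let $b$ be multilinear in the gradients of $2k$ simple blocks whose largest frequency is $\mu<\lambda/(32k)$, and let $v$ have frequency $\nu$. Then
\[
P_\lambda(bv)-bP_\lambda v=-\int_0^1\!\!\int K_\lambda(y)\,(y\cdot\nabla\tau_{\theta y}b)\,\tau_yv\,dy\,d\theta \tag{3.13}
\]
vanishes unless $\lambda/4\le\nu\le4\lambda$. It is an average, of mass $\lesssim k\mu/\lambda$, of expressions of the form $bv$ in which the blocks have been translated separately.

By (1.5), $\Box_g\phi_\lambda=\gamma^{\alpha\beta}\partial_\alpha\partial_\beta\phi_\lambda-P_\lambda(\gamma^{\alpha\beta}\partial_\alpha\partial_\beta\phi)$. Expanding, we get commutators of $P_\lambda$ with terms
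\[
\partial^\alpha u_1\,\partial^\beta u_2\,\partial_\alpha\partial_\beta v\prod Q_0(u_l,u_{l'})
\]
in $2k$ blocks $u_i$ and a block $v$. Select a block $u_i$ of largest frequency $\mu$. By symmetry we may assume it is not $u_1$, and the term contains the factor $Q_0(u_1,\partial_\beta v)$.

If $\mu\ge\lambda/(32k)$, we estimate the two parts of the commutator separately. We use (3.9) for this factor, $L^\infty L^2$ for the selected block and $L^\infty$ for the rest. If $\mu<\lambda/(32k)$, we use (3.13), then (3.8) for this factor and $L^\infty$ for the rest. The selected block contributes $\jb\mu^{-1}w_\mu$, and $(\mu/\lambda)\jb\lambda\jb\mu^{-1}\le1$. In both cases the sum is $\lesssim\delta^2\tilde E_\lambda$ in $L^2$. This proves (3.3) for $\|\Box_g\phi_\lambda\|_{L^2}$.

\subsection*{The energy}
Lemma 1 applies to $\phi_\lambda$ with $R=P_\lambda F-F'(\partial\phi)\partial\phi_\lambda$. A term $\cM$ with $\mu_0\ge\mu_1\ge\cdots$ contributes to $R$ the function $P_\lambda\cM$ minus the $2k+1$ terms in which $P_\lambda$ is applied to one block. If $\mu_1\ge\lambda/(32k)$, this is an average of monomials of mass $\lesssim k$, and we call $u_1$ the leading block. Otherwise it is the commutator (3.13), and we call $u_0$ the leading block.

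In both cases the leading block has frequency $\lambda'\ge\lambda/(32k)$. The mass is $\lesssim k\jb\mu/\jb{\mu_0}$, where $\mu$ is the largest frequency of the other blocks. By (2.3) and the first line of (3.11), with $E$ on the leading block,
\[
\|R\|_{L^\infty L^2}+\sup_{\omega,c}\|R\|_{L^2(\Sigma_{\omega,c})}\lesssim\delta^2\tilde E_\lambda .
\]

It remains to bound the integral over $\Omega$ in (2.4) by $C\delta^2\tilde E_\lambda^2$. Including the part from $\partial_tA$, this integral is a sum over $k$ and the frequencies of averages, of mass at most $C^k$, of
\[
\min(\jb\mu,\jb{\mu''})\int_\Omega\cK(\partial\psi,\partial\psi',\partial u_1,\dots,\partial u_{2k}). \tag{3.14}
\]
All arguments are blocks. The blocks $\psi,\psi'$ have frequencies $\lambda$ and $\lambda'\ge\lambda/(32k)$, and $\mu$ is the largest frequency of the $u_i$. Exactly one block is differentiated, and $\mu''$ is its frequency.

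Let $k\ge2$. In (2.8), at least one of the two null forms avoids a chosen block $u_i$ of frequency $\mu$. Put that null form in $L^2$, the other one of $\partial\psi,\partial\psi'$ in $L^\infty L^2$, two further blocks in $L^4L^\infty$, and the rest, including the chosen block, in $L^\infty$. The chosen block cancels $\jb\mu$. So (3.14) is at most $C^kE_\lambda E_{\lambda'}\prod w_{\mu_i}$, as required.

Let $k=1$. For any four blocks $\psi,\psi',u,a$ of frequencies $\nu,\nu',\mu,\mu'$, (2.8) and (3.8) give
\[
\|\cK(\partial\psi,\partial\psi',\partial u,\partial a)\|_{L^1}\lesssim\jb\mu^{-1/2}\jb{\mu'}^{-1/2}w_\mu w_{\mu'}E_\nu E_{\nu'}. \tag{3.15}
\]
This is not enough when $\mu\gg\jb{\mu'}$, and we shall have to integrate by parts.

We first smooth the edge of $\Omega$. Let $0\le\chi_1(t)\le1$ be smooth with $|\chi_1'|\lesssim1$. We take it supported inside the time interval of $\Omega$ and equal to $1$ at distance more than $1$ from its ends. If $\Omega$ is a strip, let $\chi=\chi_1$. If $\Omega$ is cut off by $\Sigma_{\omega_0,c_0}$, let
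\[
\chi=\chi_1(t)\,\chi_0(t-x\cdot\omega_0-c_0).
\]
Here $\chi_0(-\infty)=1$, $\chi_0(\infty)=0$, and $\chi_0'$ is a fixed Schwartz function with Fourier support in $[-1,1]$. Then $|1_\Omega-\chi|\lesssim1_I(t)+\varrho$, where $|I|\le2$ and $\varrho=\jb{t-x\cdot\omega_0-c_0}^{-1}$. For a strip, $\varrho$ is absent.

In (3.14) call the two blocks $u_i$ $u$ and $a$, with frequencies $\mu\ge\mu'$. We claim that
\[
\jb\mu\,\|(1_\Omega-\chi)\cK\|_{L^1}\lesssim w_\mu w_{\mu'}E_\lambda E_{\lambda'}.
\]
If $\mu<1$, this follows from (3.15). Over $I$ it follows by putting $\partial u$ and $\partial a$ in $L^\infty$. For the part with $\varrho$ and $\mu\geq1$, note that by (2.2) and (2.7) a block $u$ satisfies $\|\varrho\,\bp_{\omega_0}u\|_{L^2}\lesssim E_\mu$. As $\varrho$ varies slowly at unit scale, Bernstein's inequality gives $\|\varrho\,\bp_{\omega_0}u\|_{L^2L^\infty}\lesssim\mu^{n/2}E_\mu$. By (2.6),
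\[
\|\varrho\,Q(u,\psi)\|_{L^2}\lesssim\jb\mu^{-1}w_\mu E_\lambda,
\]
and likewise for $\psi'$. The claim now follows from (2.8) and (3.8).

We may therefore replace $1_\Omega$ by $\chi$. The following estimate is proved in Section 4.

\begin{lemma}
Let $\psi,\psi',u,a$ be blocks of frequencies $\nu\ge\nu'\ge\mu\ge\mu'$, with $\mu\ge1$, $\nu\lesssim\nu'$ and $a$ simple. Let $y,y'$ be the translations in $\psi,\psi'$, and put $\Lambda=1+\nu\min(1,|y|+|y'|)$. Then
\[
\mu\,\Big|\int\chi\,\cK(\partial\psi,\partial\psi',\partial u,\partial a)\Big|\lesssim\Lambda\,w_\mu w_{\mu'}(E_\nu+E_{\nu'})^2. \tag{3.16}
\]
\end{lemma}

To apply it, rename the four blocks in (3.14) $\psi,\psi',u,a$ in order of decreasing frequency $\nu\ge\nu'\ge\mu_*\ge\mu'$. Then $\nu\ge\lambda$ and $\nu'\ge\lambda/32$. If the $\mu$ of (3.14) is at most $\lambda/32$, then $\mu_*=\mu$. Otherwise $\mu_*\ge\lambda/32$. In either case
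\[
\jb\mu\lesssim\jb{\mu_*}\jb\nu/\jb\lambda .
\]
If $\mu_*<1$, or if $a$ is the differentiated block, then (3.15) bounds the term by $C(\jb\nu/\jb\lambda)w_{\mu_*}w_{\mu'}E_\nu E_{\nu'}$.

In the remaining case $\nu'\ge1$. Since $\chi$ has spatial frequency at most $1$, the integral vanishes unless $\nu\lesssim\nu'$, so Lemma 3 applies. The blocks $\psi,\psi'$ have been translated only by the variable $y$ of $K_\lambda$. The average of $\Lambda$ is therefore $\lesssim\jb\nu/\jb\lambda$, and we get the bound
\[
C(\jb\nu/\jb\lambda)^2w_{\mu_*}w_{\mu'}(E_\nu+E_{\nu'})^2,\qquad\nu\approx\nu'.
\]
Both bounds sum to $C\delta^2\tilde E_\lambda^2$. Hence $\|\phi_\lambda\|_E^2\lesssim e_\lambda^2+\delta^2\tilde E_\lambda^2$, and (3.3) is proved.

\subsection*{The continuity argument}
Write (3.2) as $\tilde E=\mathcal SE$. By Schur's test, $\mathcal S$ is bounded on $\ell^1$ and $\ell^2$ with the weights
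\[
\lambda^{a}\jb\lambda^{\sigma-a},\qquad 0<a\le\sigma,\quad 7/4<\sigma<N. \tag{3.17}
\]
The weight in (3.1) is of this form. So if $\delta\le\delta_0$, then (3.3) and (3.4) give $\delta\lesssim\varepsilon+\delta^2$. After decreasing $\delta_0$, this gives $\delta\le C\varepsilon$. Choose $\varepsilon$ so that $C\varepsilon<\delta_0/2$.

Each $w_\lambda$ is continuous and nondecreasing in $T$, by (2.3) and (2.10). For our smooth solution $w_\lambda=O(\lambda^{(n-1)/2}\jb\lambda^{-j})$ for every $j$, locally uniformly in $T$. So $\delta(T)$ is finite and continuous. For the data $\tau U$, $0\le\tau\le1$, the number $\delta(0)$ is continuous in $\tau$ and vanishes at $\tau=0$. Continuity, first in $\tau$ and then in $T$, gives $\delta(T)\le C\varepsilon$ as long as the solution exists. By (3.10) the solution is global for $t\ge0$, and by time reversal also for $t\le0$. Iterating (3.3) and using (3.4), we get for all $T$
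\[
E_\lambda\le c_\lambda,\qquad W_\lambda\lesssim\lambda^{(n-1)/2}\jb\lambda c_\lambda,\qquad\text{where } c=C\sum_{j\ge0}(C\varepsilon\mathcal S)^je. \tag{3.18}
\]
For each fixed weight (3.17) and small $\varepsilon$, the norm of $c$ is bounded by a constant times that of $e$.

We now prove Theorem 2. The scaling $\phi(\kappa t,\kappa x)/\kappa$, $\kappa\in2^{\mathbb Z}$, multiplies the two Besov norms by $\kappa^{-1/2}$ and $\kappa$. We may thus assume that they are comparable, and then (3.1) holds with $C\varepsilon$ in place of $\varepsilon$. The data $\sum_{2^{-j}\le\lambda\le2^j}P_\lambda U$ lie in $H^\infty$. They give global solutions $\phi^j$, normalized by $\phi^j(0,0)=f_0(0)$, which all satisfy (3.18) with the sequence $c$ belonging to $U$.

Since $\sum\lambda^{n/2}\jb\lambda c_\lambda<\infty$, the functions $\partial\phi^j$ and $\nabla\partial\phi^j$ are bounded and equicontinuous. By (1.5) the same holds for $\partial_t^2\phi^j$. A subsequence converges locally in $C^2$ to a solution with the given data, and $\|P_\lambda\partial\phi(t)\|_2\le c_\lambda$ by Fatou's lemma. This gives the stated bounds. Uniqueness of $C^2$ solutions is the classical consequence of the energy inequality for (1.5) in backward cones.

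For Theorem 1, the hypothesis implies (3.1) with $C\varepsilon$, so we have the solution just constructed. Taking $a=1/8$ and $\sigma=s-1$ in (3.17), we get
\[
\sum_\lambda\lambda^{1/4}\jb\lambda^{2s-9/4}c_\lambda^2\lesssim\|U\|_{H^{s-1}}^2. \tag{3.19}
\]
The conserved energy of $\phi^j$ has density $\frac12|\partial\phi^j|^2+O(|\partial\phi^j|^4)$, so $\|\partial\phi(t)\|_2\lesssim\|U\|_2$. This and (3.19) give the bound in $H^{s-1}$. They also show that the high frequency tails of $\partial\phi(t)$ are small in $H^{s-1}$ uniformly in $t$. As $\partial^2\phi\in L^\infty L^2$, it follows that $\partial\phi\in C(\R;H^{s-1})$.

Finally we prove scattering. By (3.8), (3.18) and (3.19),
\[
\|Q(\phi,\phi)\|_{L^2}\lesssim\sum_{\mu\le\nu}\mu^{(n-1)/2}\jb\mu c_\mu c_\nu<\infty .
\]
If $v$ is a free wave with Schwartz data, (2.11) and Lemma 1 with $A=m$ give $\|Q(\phi,v_t)\|_{L^2}\lesssim\|\partial v(0)\|_{H^1}$. Both bounds are uniform in $T$ and pass from $\phi^j$ to $\phi$ by Fatou's lemma. With $\pi=\phi_t+F^0$, (1.4) gives
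\[
\frac d{dt}\int(\pi\cdot v_t+\nabla\phi\cdot\nabla v)\,dx=\int F^\alpha\cdot\partial_\alpha v_t\,dx .
\]
The integrand on the right is $O(|Q(\phi,\phi)||Q(\phi,v_t)|)$. By duality, $(\pi,\nabla\phi)(t)$, pulled back by the free wave group, converges in $H^{-1}$ as $t\to\pm\infty$. Moreover $\|F^0(t)\|_2\to0$, because $F^0\in L^2$ and $\partial_tF^0\in L^\infty L^2$. So the pullback of $\partial\phi(t)$ converges in $H^{-1}$. By the uniform bound on the tails it converges in $H^{s-1}$. It remains only to prove Lemma 3.

\section{The proof of the quartic estimate}

Put $E=E_\nu+E_{\nu'}$ and $\kappa=\jb{\mu'}$, so that $1\le\kappa\lesssim\mu\le\nu$. We begin with majorants for the two blocks of high frequency. Let $v,v'$ be the simple blocks from which $\psi,\psi'$ are formed, and write $f^*=\nu^n\jb{\nu\,\cdot}^{-n-1}*|f|$. With sums over the two pairs $(v,\psi)$ and $(v',\psi')$, define
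\begin{gather*}
\Gamma_\omega=\sum(\bp_\omega v)^*,\qquad \cD=\cE+\sum(\partial v)^*,\\
\cE=\sum\Big(\nu^{-1}(\Box v)^*+\nu^{-2}(\partial_t\Box v)^*+|\partial\phi||Q(\phi,\psi)|\Big),\\
\cG=|\chi_1'|\cD+|\chi_0'|(\Gamma_{\omega_0}+\cE)+|Q(\phi,\partial\phi)|\cD
+\sum\Big(|Q(\phi,\psi)|+\nu^{-1}|Q(\phi,\partial v)|+|\Box_gv|\Big).
\end{gather*}
The term with $\chi_0'$ is omitted if $\chi=\chi_1$. We have
\[
\sup_{\omega,c}\|\Gamma_\omega\|_{L^2(\Sigma_{\omega,c})}+\|\cE\|_Y+\|\cD\|_{L^\infty L^2}\lesssim E,\qquad\|\cG\|_{L^2}\lesssim\Lambda E. \tag{4.1}
\]
All of this follows from (3.10) and the definition of $E_\nu$, except the bound for $\Box_gv$. For that, write $\Box_gv=\tau_y\Box_g\phi_\nu+(\gamma-\tau_y\gamma)^{\alpha\beta}\partial_\alpha\partial_\beta v$. Every term in $\gamma^{\alpha\beta}$ or $D\gamma^{\alpha\beta}$ contains an undifferentiated factor $\partial^\alpha\phi$ or $\partial^\beta\phi$. Hence, also when $\phi$ is translated,
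\[
|\gamma^{\alpha\beta}\partial_\alpha\partial_\beta v|+|D\gamma^{\alpha\beta}\,\partial_\alpha\partial_\beta v|\lesssim|Q(\phi,\partial v)|. \tag{4.2}
\]
By (3.10), $\|\Box_gv\|_{L^2}\lesssim(1+\nu\min(1,|y|))E$.

By frequency localization and (2.7), $\Gamma_\omega\lesssim\cD$, and both $\psi$ and $\psi'$ satisfy
\[
\begin{gathered}
\nu|\psi|+|\partial\psi|+\nu^{-1}|\partial^2\psi|\lesssim\cD,\qquad|\Box\psi|\lesssim\nu\cE,\\
|\bp_\omega\psi|+(\bp_\omega\psi)^*+\nu^{-1}|\bp_\omega\partial\psi|\lesssim\Gamma_\omega+\cE .
\end{gathered}\tag{4.3}
\]
Given two directions $\omega_1,\omega_2$, we write $\ell_i,L_i,\bp_i,\Gamma_i$ for $\ell_{\omega_i}$ and so on, also for $i=0$. Put $m_{12}=Q_0(\ell_1,\ell_2)=1-\omega_1\cdot\omega_2$. Since $m_{12}\le|\omega_1-\omega_2|$, $\nu|\psi|\lesssim(\nabla\psi)^*$ and $(\omega_1-\omega_2)\psi_t=\bp_1\psi-\bp_2\psi$,
\[
m_{12}\,\nu|\psi|\lesssim\Gamma_1+\Gamma_2+\cE. \tag{4.4}
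\]
The identity $2\partial_tL_\omega=\bp_\omega\cdot\bp_\omega+\Box$ gives
\[
\Delta L_\omega\psi=\bp_\omega\cdot\big(\nabla L_\omega\psi-\tfrac12(\omega\cdot\nabla)\bp_\omega\psi\big)-\tfrac12\,\omega\cdot\nabla\Box\psi .
\]
Inverting $\Delta$ at frequency $\nu$, we obtain
\[
L_\omega\psi=\bp_\omega\cdot\Psi+O(\cE),\qquad\nu|\Psi|\lesssim\Gamma_\omega+\cE. \tag{4.5}
\]

We now expand $a$ and $u$ in plane waves. Let $z_1$ be the amplitude of $a$, and $z_2$ that of the simple block from which $u$ is formed. Let $Z_i,\dot Z_i,\Phi_i$ be their majorants from (3.5). If $u$ is simple, put $\tilde z=\mu\,\partial_c^{-1}z_2$. If $u$ is differentiated, put $\tilde z=\mu\jb\mu^{-1}z_2$. In both cases $\tilde z$ obeys (3.5) with the majorants $Z_2,\dot Z_2$, and by (2.10)
\[
\mu\,\partial u=\int\ell_\omega\,\partial_c\tilde z(t,\omega,t-x\cdot\omega)\,d\omega+O([\dot Z_2]).
\]
By (3.6) and (3.7), the error contributes at most $Cw_\mu w_{\mu'}E^2$ to (3.16). What remains is the integral over $\omega_1,\omega_2$ of
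\[
\int\chi\,H_2\,X,\qquad H(t,c_1,c_2)=z_1(t,\omega_1,c_1)\,\tilde z(t,\omega_2,c_2). \tag{4.6}
\]
Here $H_i=\partial H/\partial c_i$, a dot denotes $\partial/\partial t$ at fixed $c_1,c_2$, and all functions are evaluated at $c_i=t-x\cdot\omega_i$. The factor $X$ is one of
\[
X_1=L_1\psi\,L_2\psi',\qquad X_2=L_2\psi\,L_1\psi',\qquad X_3=m_{12}Q_0(\psi,\psi').
\]

We split $H$ according to which amplitude dominates. With norms in $L^2(dc)$, which we may assume nonzero, let
\[
K=\Big(\frac\mu\kappa\Big)^{1/2}\frac{\|\Phi_2\|}{\|\Phi_1\|},\qquad\theta=\frac{K\Phi_1(c_1)}{K\Phi_1(c_1)+\Phi_2(c_2)},\qquad H^\sharp=\theta H,\qquad H^\flat=(1-\theta)H .
\]
By (3.5), $|\partial_{c_1}^i\partial_{c_2}^j\theta|\lesssim\kappa^i\mu^j\theta(1-\theta)$ when $i+j\ge1$. Hence
\[
\begin{gathered}
|\partial_{c_1}^i\partial_{c_2}^jH^\sharp|\lesssim\kappa^i\mu^j\theta Z_1Z_2,\qquad|\partial_{c_1}^i\partial_{c_2}^jH^\flat|\lesssim\kappa^i\mu^j(1-\theta)Z_1Z_2,\\
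|\partial_{c_2}^j\dot H^\sharp|+|\partial_{c_2}^j\dot H^\flat|\lesssim\mu^j(\dot Z_1Z_2+Z_1\dot Z_2).
\end{gathered}\tag{4.7}
\]
Call an integrand \emph{acceptable} if it is bounded by a constant times the sum of
\begin{gather*}
\kappa\,\theta Z_1Z_2\Gamma_1^2,\qquad\mu(1-\theta)Z_1Z_2\Gamma_2^2,\qquad\kappa Z_1Z_2\Gamma_1\Gamma_2, \tag{4.8}\\
\mu Z_1Z_2\,\cE\cD,\qquad(\dot Z_1Z_2+Z_1\dot Z_2)\cD^2,\qquad Z_1Z_2\,\cG\cD. \tag{4.9}
\end{gather*}
The integral of an acceptable term over $t,x,\omega_1,\omega_2$ is $\lesssim\Lambda w_\mu w_{\mu'}E^2$. To see this for (4.8), use
\[
\theta\Phi_2\le K\Phi_1,\qquad(1-\theta)\Phi_1\le\Phi_2/K,\qquad\|\Phi_i\Gamma_i\|_{L^2}\lesssim\|\Phi_i\|E .
\]
Each of the three space-time integrals is then $\lesssim(\kappa\mu)^{1/2}\|\Phi_1\|\|\Phi_2\|E^2$, and integration in $\omega_1,\omega_2$ gives $(\kappa\mu)^{1/2}W_{\mu'}W_\mu E^2\le w_{\mu'}w_\mu E^2$. In (4.9), the functions $\cE,\cD,\cG$ do not depend on $\omega_1,\omega_2$. We integrate in these variables first and then use (3.6), (4.1) and H\"older's inequality.

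It now suffices to reduce both parts of (4.6) to acceptable terms. There are no boundary terms in the integrations by parts, since $\chi$ has compact support in time. We use (4.3), (4.7) and $|\partial\chi|\lesssim1$ throughout.

\subsection*{The part $H^\flat$}
The form $S_0=X_1+X_2-X_3$ vanishes if $\partial\psi$ or $\partial\psi'$ is replaced by $\ell_2$. By (2.1), $|S_0|\lesssim|\bp_2\psi||\bp_2\psi'|$, so $H_2^\flat S_0$ is acceptable.

In $X_2$ insert (4.5) with $\omega=\omega_2$. The error $O(\cE)$ gives an acceptable term. Since $\bp_2c_2=0$, integration by parts turns the main term into minus the integral of
\[
\chi H_2^\flat\,\Psi\cdot\bp_2L_1\psi'+\big(\chi H^\flat_{12}\,\bp_2c_1+H_2^\flat\,\bp_2\chi+\chi\dot H_2^\flat\,\omega_2\big)\cdot\Psi\,L_1\psi' .
\]
The first term is $\lesssim\mu(1-\theta)Z_1Z_2(\Gamma_2+\cE)^2$. The next two are $\lesssim\kappa Z_1Z_2(\Gamma_2+\cE)(\Gamma_1+\cE)$, because $\mu\le\nu$. The last is bounded by the second expression in (4.9). The form $X_1$ is treated by exchanging $\psi$ and $\psi'$, and $X_3=X_1+X_2-S_0$.

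\subsection*{The part $H^\sharp$}
The $X_i$ are linear combinations of $S_0$, $S_1=X_3-X_1+X_2$ and $S_2=X_3+X_1-X_2$. We have $S_1=V\cdot\partial\psi$, where
\[
V^\alpha=m_{12}\,\partial^\alpha\psi'-\ell_1^\alpha L_2\psi'+\ell_2^\alpha L_1\psi' .
\]
One checks that
\[
\dv V=m_{12}\Box\psi',\qquad V\cdot\ell_2=0,\qquad V\cdot\ell_1=2m_{12}L_1\psi' .
\]
Also $V\cdot\ell_0$ vanishes if $\partial\psi'$ is replaced by $\ell_0$, so $|V\cdot\partial\chi|\lesssim\cG$. Hence
\[
\int\chi H_2^\sharp S_1=-\int\psi\,\big(2\chi H_{12}^\sharp m_{12}L_1\psi'+\chi H_2^\sharp m_{12}\Box\psi'+\chi\dot H_2^\sharp V^0+H_2^\sharp\,V\cdot\partial\chi\big).
\]
By (4.4) the first term is $\lesssim\kappa\theta Z_1Z_2(\Gamma_1+\Gamma_2+\cE)(\Gamma_1+\cE)$, which is acceptable. The other three are bounded by the three expressions in (4.9), in that order. The form $S_2$ is treated by exchanging $\psi$ and $\psi'$.

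For $S_0$ we use instead the current
\[
V^\alpha=L_1\psi\,\partial^\alpha\psi'+L_1\psi'\,\partial^\alpha\psi-\ell_1^\alpha Q_0(\psi,\psi').
\]
It satisfies $V\cdot\ell_2=S_0$, $V\cdot\ell_1=2L_1\psi\,L_1\psi'$ and $|V\cdot\ell_0|\lesssim|\bp_0\psi||\bp_0\psi'|$. In particular $|V\cdot\partial\chi|\lesssim\cG\cD$. Integrating the divergence of $\chi H^\sharp V$ gives
\[
\int\chi H_2^\sharp S_0=-\int\big(2\chi H_1^\sharp L_1\psi\,L_1\psi'+\chi\dot H^\sharp V^0+H^\sharp V\cdot\partial\chi+\chi H^\sharp\dv V\big).
\]
The first three terms are acceptable. In the last one,
\[
\dv V=\Box\psi\,L_1\psi'+\Box\psi'\,L_1\psi,
\]
and the bound $|\Box\psi|\lesssim\nu\cE$ would lose a factor $\nu/\mu$. We therefore pass to $\Box_g$. Let
\[
V_\gamma^\alpha=\gamma^{\alpha\beta}(L_1\psi\,\partial_\beta\psi'+L_1\psi'\,\partial_\beta\psi)-\ell_1^\alpha\gamma^{\beta\sigma}\partial_\beta\psi\,\partial_\sigma\psi' .
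\]
From the form of $\gamma$ in (1.5) and from (3.10) we get $|V_\gamma|\lesssim\cE\cD$, and
\[
\begin{aligned}
|\partial_\alpha\gamma^{\alpha\beta}\,\partial_\beta\psi|&\lesssim|Q(\phi,\psi)|+|Q(\phi,\partial\phi)||\partial\psi|\lesssim\cG,\\
|D\gamma^{\alpha\beta}\,\partial_\alpha\psi\,\partial_\beta\psi'|&\lesssim(|Q(\phi,\psi)|+|Q(\phi,\psi')|)\,\cD\lesssim\cG\cD .
\end{aligned}
\]
Consequently
\[
\dv V=\Box_g\psi\,L_1\psi'+\Box_g\psi'\,L_1\psi-\dv V_\gamma+O(\cG\cD).
\]
The last term gives an acceptable contribution. So does $\dv V_\gamma$ after an integration by parts, because
\[
|\partial(\chi H^\sharp)|\lesssim\mu Z_1Z_2+\dot Z_1Z_2+Z_1\dot Z_2 .
\]
If $\psi$ is simple, then $|\Box_g\psi|\le\cG$, and its term is acceptable. If $\psi=\jb\nu^{-1}v_t$, then $\Box_g\psi=\jb\nu^{-1}\partial_t\Box_gv+O(\cG)$ by (4.2), and we integrate by parts in $t$. This leaves
\[
\jb\nu^{-1}\Box_gv\ \partial_t(\chi H^\sharp L_1\psi'),
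\]
which is acceptable since $|\Box_gv|\le\cG$ and $|\Box_gv|\lesssim\nu\cD$. The term with $\Box_g\psi'$ is the same. This proves Lemma 3, and with it Theorems 1 and 2.

\begin{thebibliography}{CLM}
\bibitem[AAI]{AAI} P. Allen, L. Andersson and J. Isenberg, \emph{Timelike minimal submanifolds of general co-dimension in Minkowski space time}, J. Hyperbolic Differ. Equ. 3 (2006), 691--700.
\bibitem[AIT]{AIT} A. Ai, M. Ifrim and D. Tataru, \emph{The time-like minimal surface equation in Minkowski space: low regularity solutions}, Invent. Math. 235 (2024), 745--891.
\bibitem[B]{B} S. Brendle, \emph{Hypersurfaces in Minkowski space with vanishing mean curvature}, Comm. Pure Appl. Math. 55 (2002), 1249--1279.
\bibitem[CLM]{CLM} Y. Cai, Z. Lei and N. Masmoudi, \emph{Global well-posedness for 2D nonlinear wave equations without compact support}, J. Math. Pures Appl. 114 (2018), 211--234.
\bibitem[GH]{GH} G. Gibbons and C. Herdeiro, \emph{Born--Infeld theory and stringy causality}, Phys. Rev. D 63 (2001), 064006.
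\bibitem[GLY]{GLY} M. Gao, J. Li and H. Yin, \emph{Long time smooth solutions of 3D cubic quasilinear wave systems with small weakly decaying initial data}, arXiv:2604.17683.
\bibitem[HKM]{HKM} T. Hughes, T. Kato and J. Marsden, \emph{Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity}, Arch. Rational Mech. Anal. 63 (1977), 273--294.
\bibitem[IT]{IT} M. Ifrim and D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, Forum Math. Pi 11 (2023), e29.
\bibitem[KM]{KM} S. Klainerman and M. Machedon, \emph{Space-time estimates for null forms and the local existence theorem}, Comm. Pure Appl. Math. 46 (1993), 1221--1268.
\bibitem[KR]{KR} S. Klainerman and I. Rodnianski, \emph{Bilinear estimates on curved space-times}, J. Hyperbolic Differ. Equ. 2 (2005), 279--291.
\bibitem[KT]{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.
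\bibitem[L]{L} H. Lindblad, \emph{A remark on global existence for small initial data of the minimal surface equation in Minkowskian space time}, Proc. Amer. Math. Soc. 132 (2004), 1095--1102.
\bibitem[M]{M} A. Majda, \emph{Compressible fluid flow and systems of conservation laws in several space variables}, Springer, 1984.
\bibitem[MR]{MR} G. Moschidis and I. Rodnianski, \emph{On well-posedness for the timelike minimal surface equation}, arXiv:2504.01244.
\bibitem[S]{S} A. Stefanov, \emph{Global regularity for the minimal surface equation in Minkowskian geometry}, Forum Math. 23 (2011), 757--789.
\bibitem[T]{T} D. Tataru, \emph{On global existence and scattering for the wave maps equation}, Amer. J. Math. 123 (2001), 37--77.
\bibitem[Ta]{Ta} T. Tao, \emph{Global regularity of wave maps II. Small energy in two dimensions}, Comm. Math. Phys. 224 (2001), 443--544.
\bibitem[W]{W} W. W. Y. Wong, \emph{Global existence for the minimal surface equation on $\R^{1,1}$}, Proc. Amer. Math. Soc. Ser. B 4 (2017), 47--52.
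\bibitem[WZ]{WZ} S. Wang and Y. Zhou, \emph{Global well-posedness for radial extremal hypersurface equation in $(1+3)$-dimensional Minkowski space-time in critical Sobolev space}, arXiv:2212.08828.
\bibitem[ZZ]{ZZ} Z. Zhang and Y. Zhou, \emph{Non-time-decaying global classical solutions to nonlinear wave equations in 3D under the null condition}, arXiv:2608.29500.
\end{thebibliography}

\end{document}
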